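# Reflection positivity of $\Phi^4_3$ on manifolds with a dissecting involution, and an interacting quantum field on three-dimensional de Sitter space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, on every closed Riemannian 3-manifold and at every positive coupling, the cutoff Gibbs measures of the $\Phi^4_3$ model converge. The limit is reflection positive for every dissecting isometry. On $\mathbb S^3$ we then carry out the Wick rotation. This gives a local, covariant, non-free quantum field theory on de Sitter space $\mathrm{dS}^3$.

## 1. Introduction

An isometric involution $\sigma$ of a connected Riemannian manifold $M$ is *dissecting* if its fixed point set $\Sigma$ disconnects $M$. Then $\Sigma$ is a hypersurface, and $\sigma$ exchanges the two components $M_\pm$ of $M\setminus\Sigma$. Neeb and Ólafsson [NO1] classified the irreducible symmetric spaces with such an involution. Their motivation was to construct relativistic quantum fields through reflection positivity. We carry out this construction for an interacting field in dimension three.

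### Previous results

* The free field is reflection positive for every dissecting isometry [AFG, Di, JR]. On spheres, the resulting representations of the Lorentz group are determined in [NO2].
* In dimension two, the interacting $P(\phi)_2$ model has been constructed on $\mathbb S^2$ and $\mathrm{dS}^2$ [FHN, BJM, JM].
* In flat space, $\Phi^4_3$ goes back to [GJ1, FO]. Its reflection positivity can be obtained from lattice approximations [GH]. The Markov property is known on flat tori and cylinders [BGu].
* On closed 3-manifolds, Bailleul, Dang, Ferdinand and Tô [BDFT] constructed an invariant measure for the $\Phi^4_3$ Langevin dynamics. They list as open problems the description by limits of Gibbs measures, exponential moments, reflection positivity, and the Wick rotation from $\mathbb S^3$ to $\mathrm{dS}^3$.
* Bailleul, Dang, Ferdinand, Leclerc and Lin [BDFLL] showed that spectral cutoffs destroy reflection positivity. They state reflection positivity of the limit of the cutoff measures on $\mathbb S^3$ as an open problem.

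### Results

Let $M$ be a closed connected Riemannian 3-manifold and $D=(1-\Delta)^{1/2}$. Let $\Phi$ be the free field, with covariance $D^{-2}$. For a real Schwartz function $k$, let $\mu_k$ be the law of $k(D)\Phi$ and $C(x,y)$ its covariance. For bounded measurable functions $\lambda\ge0$ and $v$, put

$$
V(\phi)=\int_M\Big(\tfrac14\lambda:\!\phi^4\!:+\tfrac12(\gamma+v\lambda):\!\phi^2\!:\Big)dx,\qquad \gamma(x)=6\lambda(x)\int_M C(x,y)^3\lambda(y)\,dy,
$$

with Wick ordering relative to $\mu_k$. Let $\nu_{k,\lambda,v}$ be the probability measure proportional to $e^{-V}\mu_k$. Here $\gamma$ is the usual second-order mass counterterm, and $v$ is an arbitrary finite mass or curvature term.

**Theorem A.** *Let $\lambda_0>0$ be a constant and $v\in L^\infty(M)$. There is a probability measure $\nu$ on $H^{-1}(M)$ such that*

$$\nu_{\chi(\varepsilon\,\cdot),\lambda_0,v}\longrightarrow\nu\quad\text{weakly as }\varepsilon\to0$$

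*for every real Schwartz function $\chi$ with $\chi(0)=1$. It is invariant under all isometries preserving $v$. It satisfies $\int\exp(\eta\|\phi\|_{H^{-1}}^4)\,d\nu<\infty$ for some $\eta>0$, gives measure zero to $L^2(M)$, and is not Gaussian.*

For open $O\subset M$, let $\mathcal F(O)\subset L^2(\nu)$ consist of the functions measurable with respect to $\{\phi(f):f\in C_c^\infty(O)\}$.

**Theorem B.** *If $\sigma$ is a dissecting isometric involution preserving $v$, then*

$$\int\overline{\sigma F}\,F\,d\nu\ge0\qquad\text{for all }F\in\mathcal F(M_+).$$

Now let $M=\mathbb S^3\subset\mathbb R^4$, let $v$ be constant, and let $\sigma$ change the sign of $x_0$. Put $\mathbb S^3_+=\{x_0>0\}$. Let $\mathcal H$ be the Hilbert space obtained from $\mathcal F(\mathbb S^3_+)$ and the form $\langle[F],[G]\rangle=\int\overline{\sigma F}\,G\,d\nu$, and let $\Omega=[1]$. The equator $\mathbb S^2$ is also the time-zero slice of

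$$\mathrm{dS}^3=\{-x_0^2+x_1^2+x_2^2+x_3^2=1\}.$$

**Theorem C.** *The space $\mathcal H$ carries a continuous unitary representation $\mathsf U$ of $\mathrm{SO}_{1,3}(\mathbb R)_0$ fixing $\Omega$. It also carries an isotone, additive net of von Neumann algebras $\mathfrak A(O)$, indexed by open $O\subset\mathrm{dS}^3$ and generated by the Lorentz transforms of the time-zero fields. They have the following properties.*

1. *Covariance: $\mathsf U(g)\mathfrak A(O)\mathsf U(g)^{-1}=\mathfrak A(gO)$.*
2. *Locality: the algebras of spacelike separated regions commute.*
3. *For the wedge $\mathcal W=\{x_1>|x_0|\}$, the vector $\Omega$ is cyclic and separating for $\mathfrak A(\mathcal W)$. The modular operator is $e^{-2\pi L}$, where $L$ generates the boosts of $\mathcal W$. Moreover $\mathfrak A(\mathcal W)'=\mathfrak A(-\mathcal W)$.*
4. *The vacuum distribution of the time-zero field is not Gaussian.*

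To my knowledge this is the first non-perturbative construction of an interacting field on a de Sitter space of dimension greater than two. I do not prove the expected equality of $\nu$ with the dynamically defined measure of [BDFT], nor the Markov property.

### Method

We use the variational method of Barashkov and Gubinelli [BG], including their change of drift. The new estimate is Proposition 8. It gives a rate for removing the cutoff that is uniform over couplings $\lambda(x)$ which may vanish to high order on a hypersurface.

For a coupling that vanishes to sixth order on $\Sigma$, the part of the cutoff interaction that crosses $\Sigma$ is negligible. Uniformity then lets us pass to constant coupling. In dimension two, discarding a strip around the mirror is used in [DDJ].

For Theorem C, the new ingredient is a bound on the spin content of localized vectors (Lemma 11), which yields locality. A $C^*$-algebraic reconstruction scheme on spheres was proposed earlier by Schlingemann [Sch]; we do not use it.

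## 2. Gaussian estimates

### Admissible data

Triangulate $M$ smoothly and cut each tetrahedron into four hexahedra. This writes $M$ as a finite union of bi-Lipschitz images of $[0,1]^3$ with disjoint interiors. The images of the dyadic cubes of side $2^{-j}$ are the *cells of level $j$*.

Fix constants $A\ge1$ and $A_j$, $j\geq 0$. We call $(k,\lambda,v)$ *admissible* if $|s^jk^{(j)}(s)|\le A_j$, $|v|\le A$, and

$$
0\le\lambda\le A,\qquad\int_M\lambda^{-1/A}\le A,\qquad\sup_\square\lambda\le\frac{A}{|\square|}\int_\square\lambda\quad\text{for every cell }\square. \tag{2.1}
$$

All estimates in Sections 2–4 are uniform over admissible data. We use three conventions.

* The letter $\theta$ denotes a positive constant that may decrease from line to line.
* A bound containing $t^{a+}$ holds with $t^{a+\kappa}$ for every $\kappa>0$.
* We write $F\prec G$ if $F\le RG$ for a random variable $R$ each of whose moments is bounded uniformly in all parameters. In estimates involving arbitrary functions $g,g_i$, the variable $R$ does not depend on them.

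The relation $\prec$ is stable under products and under integration against deterministic integrable weights.

### Scale decomposition

Put $K_t(x,y)=t^3(1+t\,d(x,y))^{-20}$ for $t\ge1$. We use a standard consequence of finite propagation speed [CGT]: if $f$ ranges over a bounded set of even functions in $C_c^\infty(\mathbb R)$, then $|f(D/t)(x,y)|\lesssim K_t(x,y)$.

In particular these operators are uniformly bounded on every $L^q$. Also, Bernstein's inequality $\|g\|_\infty\lesssim t^{3/q}\|g\|_q$ holds when $g$ has $D$-spectrum in $[1,t]$. The double-integral description of $H^s$ gives

$$
\iint K_t(x,y)|g(x)-g(y)|^2\,dx\,dy\lesssim t^{-2s}\|g\|_{H^s}^2\qquad(0<s<1). \tag{2.2}
$$

Until Corollary 9, the function $k$ has compact support. Choose a smooth $w\ge0$ supported in $[\frac12,1]$ with $\int w(s)^2\,ds/s=1$. Choose an even smooth $p$ with $0\le p\le1$, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. For $t\ge1$ set

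$$
J_t=t^{-1/2}w(D/t)k(D)D^{-1},\qquad C_t=\int_1^tJ_s^2\,ds,\qquad P_t=p(D/t).
$$

Then $C_\infty=C$, $\|J_t\|_{L^2\to H^s}\lesssim t^{s-3/2}$, and $P_tJ_s=0$ for $s\ge t$. With $d=d(x,y)$, the kernels satisfy

$$
|\dot C_t|\lesssim t^{-3}K_t,\qquad|C_t|\lesssim\frac t{1+td},\qquad|C_\infty-C_T|\lesssim T^{-1/5}d^{-6/5}. \tag{2.3}
$$

The last two bounds follow by integrating the first.

Let $B$ be a Brownian motion in a finite-dimensional spectral subspace containing the range of $k(D)$. Put $X_t=\int_1^tJ_s\,dB_s$, so that $X_\infty$ has law $\mu_k$. Since $J_t=0$ for large $t$, we are in effect working on a finite time interval. With Wick ordering relative to $C_t$, define

$$
a_t=\lambda:\!X_t^3\!:,\qquad b_t=3\lambda:\!X_t^2\!:,\qquad Y_t=-\int_1^t\dot C_sa_s\,ds.
$$

The processes $X,a,b$ are martingales. Define $\gamma_t$ like $\gamma$, with $C_t$ in place of $C$, and put $m_t=\gamma_t+v\lambda$. Then

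$$
\dot\gamma_t(x)=\int\Gamma_t(x,y)\,dy,\qquad\Gamma_t(x,y)=18\lambda(x)\lambda(y)C_t(x,y)^2\dot C_t(x,y),\qquad|\Gamma_t|\lesssim t^{-1}K_t.
$$

We also use the norm $\|g\|_*=\sup_{j\ge0}2^{-3j/5}\|P_{2^j}g\|_\infty$. It satisfies

$$
\|g\|_*\lesssim\|g\|_{H^{9/10}},\qquad\|g\|_4\lesssim\|g\|_{H^{9/10}}^{9/20}\|g\|_*^{11/20}. \tag{2.4}
$$

The first bound is Bernstein's inequality. For the second, apply $\|\cdot\|_4\lesssim\|\cdot\|_2^{9/20}\|\cdot\|_\infty^{11/20}$ to each dyadic block $(P_{2^{j+1}}-P_{2^j})g$. The sum converges because $\frac9{10}\cdot\frac9{20}>\frac35\cdot\frac{11}{20}$.

**Lemma 1.** *We have*

$$
\|X_t\|_\infty\prec t^{1/2+},\qquad\|b_t\|_\infty\prec t^{1+},\qquad\|\dot Y_t\|_\infty\prec t^{-3/2+},
$$

$$
\|Y_t\|_\infty+\|Y_t\|_{H^{1/3}}+\|X_t\|_*\prec1,\qquad\|X_\infty-X_T\|_{H^{-1}}\prec T^{-1/2}.
$$

*Proof.* By (2.3), the Gaussian variables $X_t(x)$ and $P_rX_t(x)$ have variances $O(t)$ and $O(r)$. Bernstein's inequality with $q$ large gives the bounds on $\|X_t\|_\infty$ and $\|X_t\|_*$. The bounds on $b$, $\dot Y$ and $Y$ follow, since $\dot Y_t$ has spectrum in $[t/2,t]$. The last bound follows from Weyl's law. ∎

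From now on we often omit the subscript $t$. Define

$$
\xi_1=b\dot Y+\int\Gamma(\cdot,y)X(y)\,dy,\qquad\xi_2=b\,(\dot Cb)-\dot\gamma,\qquad\xi_3=\lambda X\dot Y.
$$

**Lemma 2.** *For $i=2,3$,*

$$
|\langle\xi_1,g\rangle|\prec t^{-1-\theta}\|g\|_{H^{9/10}},\qquad|\langle\xi_i,g_1g_2\rangle|\prec t^{-1-\theta}\|g_1\|_{H^{1/3}}\|g_2\|_{H^{1/3}}.
$$

*Proof.* Write $X=X_t(x)$, $X'=X_t(y)$ and $c=C_t(x,y)$. Wick's formula gives

$$
\begin{aligned}
:\!X^2\!:\,:\!X'^3\!:&=\;:\!X^2X'^3\!:+\,6c:\!XX'^2\!:+\,6c^2X',\\
:\!X^2\!:\,:\!X'^2\!:&=\;:\!X^2X'^2\!:+\,4c:\!XX'\!:+\,2c^2,\\
X:\!X'^3\!:&=\;:\!XX'^3\!:+\,3c:\!X'^2\!:.
\end{aligned}
$$

In $\xi_1$ and $\xi_2$ the terms with $c^2$ cancel. Hence each $\xi_i(x)$ is a finite sum of multiples of terms

$$
\xi(x)=\int\lambda(x)\lambda(y)\dot C_t(x,y)\,c^{\,e}:\!X^jX'^{\,n-j}\!:dy .
$$

For $\xi_1$ we have $n\ge3$ and $n+2e=5$. For $\xi_2$ and $\xi_3$ we have $n\ge2$ and $n+2e=4$.

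In $\mathbb E\,\xi(x)\xi(x')$ there are $n$ contractions between $\{x,y\}$ and $\{x',y'\}$. By (2.3), each is bounded by a constant times

$$t\,(1+td(x,x'))^{-1}(1+td(x,y))(1+td(x',y')).$$

Integrating over $y$ and $y'$ gives

$$|\mathbb E\,\xi(x)\xi(x')|\lesssim t^{n+2e-6}(1+td(x,x'))^{-n}.$$

Take $r=4t^{3/5}$. For $0\le\tau<3$ with $\tau\le n$, it follows that $\mathbb E|P_r\xi(x)|^2\lesssim t^{n+2e-6}(r/t)^\tau$. Use $\tau=11/4$ for $\xi_1$ and $\tau=2$ for the others. Gaussian hypercontractivity and Bernstein's inequality give

$$
\|P_r\xi_1\|_\infty\prec t^{-21/20+},\qquad\|P_r\xi_{2}\|_\infty+\|P_r\xi_3\|_\infty\prec t^{-7/5+}.
$$

For the high frequencies, Lemma 1 gives $\|\xi_1\|_\infty\prec t^{-1/2+}$ and $\|\xi_2\|_\infty+\|\xi_3\|_\infty\prec t^{-1+}$. These are paired with

$$
\|(1-P_r)g\|_2\lesssim t^{-27/50}\|g\|_{H^{9/10}},\qquad\|(1-P_r)(g_1g_2)\|_1\lesssim t^{-1/5}\|g_1\|_{H^{1/3}}\|g_2\|_{H^{1/3}}.
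$$

The last bound uses $P_r1=1$ and (2.2). All the resulting exponents are below $-1$. ∎

Write $\|g\|_{q,\lambda}$ for the norm of $L^q(\lambda\,dx)$.

**Lemma 3.** *For $T\ge1$,*

$$
\Big|\int\lambda(X_\infty-X_T)g_1g_2g_3\Big|\prec T^{-1/10}\sum_{i=1}^3\|g_i\|_{H^{9/10}}\prod_{i'\ne i}\|g_{i'}\|_{4,\lambda}.
$$

*Proof.* Put $\tilde X=X_\infty-X_T$. Let $E_j$ denote averaging over the cells of level $j$ with respect to $\lambda\,dx$. By (2.1) and (2.3), each of the $O(8^j)$ values of $E_j\tilde X$ is Gaussian with variance $O(T^{-1/5}2^{6j/5})$. Thus

$$\|E_j\tilde X\|_\infty\prec T^{-1/10}2^{7j/10}.$$

The integral equals

$$
\int\lambda\,(E_0\tilde X)\,g_1g_2g_3+\sum_{j\ge0}\int\lambda\,(E_{j+1}\tilde X-E_j\tilde X)\Big(\prod_ig_i-\prod_iE_jg_i\Big).
$$

The operator $E_j$ is a contraction on $L^4(\lambda\,dx)$ and an orthogonal projection on $L^2(\lambda\,dx)$. Comparing $E_jg$ with the unweighted cell averages and using (2.2), we get

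$$\|g-E_jg\|_{2,\lambda}\lesssim2^{-9j/10}\|g\|_{H^{9/10}}.$$

Now telescope the difference of products, apply Hölder's inequality, and sum over $j$. ∎

## 3. The variational problem

A *control* is a progressively measurable process $u$, on any filtered probability space carrying the Brownian motion $B$, such that $\int\|u_t\|_2^2\,dt$ has all moments. For a real measurable functional $G$ that is bounded below, the Boué–Dupuis formula reads

$$
-\log\mathbb E\,e^{-G(B)}=\min_u\mathbb E\Big[G\Big(B+\int_1^\cdot u\Big)+\frac12\int\|u_t\|_2^2\,dt\Big]. \tag{3.1}
$$

The minimum is attained by Föllmer's drift, for which $B+\int u$ has density proportional to $e^{-G}$ with respect to Wiener measure [Le, Proposition 1 and Theorem 2]. We call it the *optimal control*. It has the required moments. Indeed, the logarithm of the density martingale is $\int^t u\,dB+\frac12\int^t\|u\|_2^2$ and is bounded above, so localization and the Burkholder–Davis–Gundy inequality bound all moments of $\int\|u\|_2^2$.

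Given a control, put

$$
z_t=u_t+J_ta_t,\qquad U_t=\int_1^tJ_sz_s\,ds,\qquad W_t=P_tU_t=P_tU_\infty,\qquad S_t=Y_t+W_t.
$$

The shift of $B$ by $\int u$ changes $X_t$ into $X_t+Y_t+U_t$. The cost of $u$ is

$$
\mathcal C(u)=\mathbb E\Big[V(X_\infty+Y_\infty+U_\infty)+\frac12\int\|u_t\|_2^2\,dt\Big].
$$

At each time $t$, define

$$
\alpha=bY+3\lambda XY^2+\lambda Y^3+m(X+Y),\qquad\beta=b+6\lambda XY+3\lambda Y^2+m,
$$

$$
\psi=\alpha+\beta W,\qquad l=z+J\psi.
$$

By Lemma 1,

$$
\|\alpha\|_\infty+\|\beta\|_\infty\prec t^{1+},\qquad\|\alpha-bY\|_\infty+\|\beta-b\|_\infty\prec t^{1/2+}. \tag{3.2}
$$

Finally set

$$
N^2=\int\|l_t\|_2^2\,dt,\qquad Q=\int\lambda U_\infty^4,\qquad\mathcal N=1+N^2+Q,\qquad\mathcal T=\int\lambda(X_\infty+Y_\infty)U_\infty^3 .
$$

**Lemma 4.** *There is a number $c=c(k,\lambda,v)$, independent of the control, such that*

$$
\mathcal C(u)=c+\mathbb E\Big[\tfrac12N^2+\tfrac14Q+\mathcal T+\int_1^\infty\mathcal E_t\,dt\Big],
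$$

*where*

$$
\begin{aligned}
\mathcal E={}&\langle\beta\dot W+\dot\gamma S,\,U-W\rangle+\langle\beta\dot Y+\dot\gamma X,\,U\rangle\\
&+6\langle\lambda(X+Y)\dot Y,\,UW-\tfrac12W^2\rangle+\tfrac12\big(\langle\dot\gamma,S^2\rangle-\|J\psi\|_2^2\big).
\end{aligned}
$$

*Proof.* We absorb into $c$ the expectation of every term that does not involve the control. At $t=\infty$, the remaining terms in the expansion of $V(X+Y+U)$ are

$$
\langle a,U\rangle+\langle\alpha,U\rangle+\tfrac12\langle\beta,U^2\rangle+\mathcal T+\tfrac14Q.
$$

Since $a$ is a martingale, $\mathbb E\langle a_\infty,U_\infty\rangle=\mathbb E\int\langle Ja,z\rangle\,dt$. Together with $\frac12\mathbb E\int\|u\|_2^2$, this gives $\frac12\mathbb E\int\|z\|_2^2$ up to a constant.

The next two terms are the final value of the adapted process

$$\langle\alpha_t,U_t\rangle+\langle\beta_t,U_tW_t-\tfrac12W_t^2\rangle,$$

which starts at $0$. The Itô drift of $\alpha$ is $\beta\dot Y+\dot\gamma(X+Y)$, and that of $\beta$ is $6\lambda(X+Y)\dot Y+\dot\gamma$. The martingale parts have all moments. So the expected final value is the expected time integral of

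$$
\langle J\psi,z\rangle+\langle\beta\dot W,U-W\rangle+\langle\beta\dot Y+\dot\gamma(X+Y),U\rangle+\langle6\lambda(X+Y)\dot Y+\dot\gamma,\,UW-\tfrac12W^2\rangle.
$$

To finish, use the two identities

$$
\tfrac12\|z\|_2^2+\langle J\psi,z\rangle=\tfrac12\|l\|_2^2-\tfrac12\|J\psi\|_2^2,\qquad YU+UW-\tfrac12W^2=S(U-W)+\tfrac12S^2-\tfrac12Y^2.\qquad∎
$$

**Lemma 5.** *For every control and every $t$,*

$$
\|U_t\|_{H^{19/20}}\prec\mathcal N^{1/2},\qquad\|U_\infty\|_{H^{9/10}}\prec\mathcal N^{1/2-\theta},\qquad|\mathcal T|\prec\mathcal N^{1-\theta},\qquad|\mathcal E_t|\prec t^{-1-\theta}\mathcal N^{1-\theta}.
$$

*Proof.* We have $\dot U=Jl-J^2\psi$ and $\|W_t\|_2\le\|U_\infty\|_2$. By (3.2),

$$\|\dot U_t\|_{H^{19/20}}\lesssim t^{-11/20}\|l_t\|_2+t^{-41/20}\|\psi_t\|_2,\qquad \|\psi_t\|_2\prec t^{1+}(1+\|U_\infty\|_2).$$

Integration gives

$$
\|U_t\|_{H^{19/20}}\prec1+N+\|U_\infty\|_2. \tag{3.3}
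$$

By (2.1) and Hölder's inequality, $\|g\|_q\lesssim\|g\|_{4,\lambda}$ for $q=4/(1+A)$. Interpolate this with $H^{1/2}\subset L^3$. For some $\vartheta\in(0,1]$ we get

$$
\|U_\infty\|_2\lesssim Q^{\vartheta/4}\|U_\infty\|_{H^{1/2}}^{1-\vartheta}\prec\mathcal N^{\vartheta/4}\big(\mathcal N^{1/2}+\|U_\infty\|_2\big)^{1-\vartheta}.
$$

Whichever term in the bracket is larger, $\|U_\infty\|_2\prec\mathcal N^{1/2-\vartheta/4}$. The first claim now follows from (3.3), and the second by interpolation. Lemma 3 with $T=1$ gives $|\mathcal T|\prec\|U_\infty\|_{H^{9/10}}Q^{1/2}+Q^{3/4}$, which is the third claim.

For the last claim, put $H=(1+\|U_t\|_{H^{9/10}})(1+\|U_\infty\|_{H^{9/10}})$, so that $H\prec\mathcal N^{1-\theta}$. The Sobolev norms of $W_t$ are bounded by those of both $U_t$ and $U_\infty$. We show that each of the four terms of $\mathcal E_t$ is $\prec t^{-1-\theta}H$ in absolute value.

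*First term.* Use (3.2), $|\dot\gamma|\lesssim t^{-1}$, and

$$\|U-W\|_2\lesssim t^{-9/10}\|U_t\|_{H^{9/10}},\qquad\|\dot W\|_2\lesssim t^{-19/10}\|U_\infty\|_{H^{9/10}}.$$

*Second term.* By the symmetry of $\Gamma$, it equals

$$
\langle\xi_1,U\rangle+6\langle\xi_3,YU\rangle+\iint\Gamma(x,y)X(x)\big(U(x)-U(y)\big)+\langle(3\lambda Y^2+m)\dot Y,U\rangle.
$$

Lemma 2 handles the first two summands. By (2.2) and Lemma 1, the other two are $\prec t^{-7/5+}H$.

*Third term.* The part containing $X$ is $6\langle\xi_3,UW-\frac12W^2\rangle$, and Lemma 2 applies. The rest is $\prec t^{-3/2+}H$.

*Fourth term.* By (3.2), replacing $\psi$ by $bS$ makes an error $\prec t^{-3/2+}H$. Moreover,

$$
\|J(bS)\|_2^2-\langle\dot\gamma,S^2\rangle=\langle\xi_2,S^2\rangle-\frac12\iint b(x)\dot C(x,y)b(y)\big(S(x)-S(y)\big)^2 .
$$

Lemma 2 handles the first summand. By (2.2) with $s=1/3$, the second is $\prec t^{-5/3+}H$. ∎

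**Lemma 6.** *Any control on $[1,T]$ can be continued so that*

$$
\|U_\infty-U_T\|_4+\Big(\int_T^\infty\|l_t\|_2^2\,dt\Big)^{1/2}\prec T^{-1/2}(1+\|U_T\|_4).
$$

*Proof.* Let $\iota_t$ be the indicator of the event $\|\beta_t\|_\infty\le t^{3/2}$. For $t>T$ take $z_t=-\iota_tJ_t\psi_t$. This means solving the finite-dimensional linear equation

$$\dot U=-\iota\,\dot C(\alpha+\beta P_tU).$$

We have $\|\dot U_t\|_4\lesssim t^{-3}\|\alpha_t\|_\infty+t^{-3/2}\|U_t\|_4$. Gronwall's inequality, whose constant here is deterministic, gives

$$\sup_{t\ge T}\|U_t-U_T\|_4\prec T^{-1/2}(1+\|U_T\|_4).$$

In particular the continuation is a control. Finally, $l=(1-\iota)J\psi$ and $1-\iota_t\le t^{-3}\|\beta_t\|_\infty^2\prec t^{-1+}$. Hence $\|l_t\|_2\prec t^{-3/2+}(1+\|U_T\|_4)$. ∎

Lemmas 4 and 5 with Young's inequality give the first bound below. The second follows from Lemma 6 with $T=1$, which provides a control with $\mathcal N\prec1$:

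$$
\mathcal C(u)-c\ge\tfrac18\mathbb E\mathcal N-O(1)\quad\text{for all }u,\qquad\min_u\mathcal C(u)-c\le O(1). \tag{3.4}
$$

**Corollary 7.** *Let $\Psi\ge0$ be a measurable functional of the path such that $\big(\Psi(B+\int u)-\mathcal N/16\big)_+\prec\mathcal N^{1-\theta}$ for all controls. Then*

$$\mathbb E\,e^{\Psi-V(X_\infty)}\lesssim\mathbb E\,e^{-V(X_\infty)}.$$

*Proof.* Apply (3.1) to $V(X_\infty)-\min(\Psi,n)$. Use (3.4) and Young's inequality, and let $n\to\infty$. ∎

## 4. Removing the cutoff uniformly

Let $d_{\rm BL}$ be the bounded Lipschitz distance between probability measures on $H^{-1}(M)$. It is complete and metrizes weak convergence.

**Proposition 8.** *Let $(k,\lambda,v)$ and $(k',\lambda,v)$ be admissible, with $k,k'$ compactly supported and equal on $[0,T]$, $T\geq1$. Then*

$$d_{\rm BL}(\nu_{k,\lambda,v},\nu_{k',\lambda,v})\lesssim T^{-\theta}.$$

*Proof.* Primes refer to $k'$. We use one spectral subspace for both cutoffs. Let $F$ be $1$-Lipschitz on $H^{-1}$ with $|F|\le1$, and put

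$$\mathcal P(F)=-\log\mathbb E\,e^{-(V+F)(X_\infty)}-c.$$

Let $u$ be the optimal control for $V+F$. By (3.4), $\mathbb E\mathcal N\lesssim1$.

*Step 1: improved integrability.* Let $\tau\in\{T,\infty\}$. By Lemmas 1 and 5 and (2.4), Corollary 7 applies to $\Psi=\|X_\tau\|_*$. Under the optimal control, $X_\tau+Y_\tau+U_\tau$ has the law of $X_\tau$ under the measure tilted by $e^{-V-F}$. Hence $\|X_\tau+Y_\tau+U_\tau\|_*\prec1$, and so $\|U_\tau\|_*\prec1$.

The function $U_\infty-U_T$ has spectrum in $[T/2,\infty)$. Lemma 5 and (2.4) therefore give

$$
\|U_\infty-U_T\|_{H^{9/10}}\prec T^{-1/20}\mathcal N^{1/2},\qquad\|U_\tau\|_4\prec\mathcal N^{9/40},\qquad\|U_\infty-U_T\|_4\prec T^{-\theta}\mathcal N^{9/40}.
$$

What matters below is that $9/40<1/4$.

*Step 2: a competitor for $k'$.* We have $J'_t=J_t$ for $t\le T$. Let $u'$ equal $u$ up to time $T$, and continue it by Lemma 6 for the cutoff $k'$. All primed and unprimed processes, including $l$ and $\mathcal E$, agree up to time $T$. By Step 1,

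$$
(N'^2-N^2)_+\prec T^{-1}\mathcal N^{9/20},\qquad\|U'_\infty-U_\infty\|_4\prec T^{-\theta}\mathcal N^{9/40}.
$$

In particular $\mathcal N'\prec\mathcal N$. Lemma 5 for $u'$ then gives $\|U'_\infty-U_\infty\|_{H^{9/10}}\prec T^{-1/20}\mathcal N^{1/2}$, as in Step 1. We conclude that

$$
|Q'-Q|\prec T^{-\theta}\mathcal N^{9/10},\qquad|\mathcal T'-\mathcal T|\prec T^{-\theta}\mathcal N^{19/20},\qquad\int_T^\infty(|\mathcal E_t|+|\mathcal E'_t|)\,dt\prec T^{-\theta}\mathcal N^{1-\theta}.
$$

For the middle bound, first replace $X_\infty+Y_\infty$ and $X'_\infty+Y'_\infty$ by $X_T+Y_T$, using Lemmas 1 and 3. Then factor $U_\infty'^3-U_\infty^3$ and use the same lemmas again. Lemma 3 applies to $X_T=X_\infty-(X_\infty-X_T)$, without the factor $T^{-1/10}$.

Finally, the two arguments of $F$ differ in $H^{-1}$ by $\prec T^{-\theta}\mathcal N^{1/2}$.

*Step 3: conclusion.* Hölder's inequality gives $\mathbb E[R\mathcal N^{1-\theta}]\le\|R\|_{L^{1/\theta}}(\mathbb E\mathcal N)^{1-\theta}\lesssim1$. So Lemma 4 and (3.1) yield

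$$\mathcal P'(F)\le\mathcal P(F)+O(T^{-\theta}).$$

The reverse inequality holds by symmetry. Subtracting the case $F=0$ removes $c$ and $c'$:

$$
\Big|\log\int e^{-F}d\nu_{k,\lambda,v}-\log\int e^{-F}d\nu_{k',\lambda,v}\Big|\lesssim T^{-\theta}.
$$

Now take $F=-\log(1+f/2)$, where $|f|\le1$ and $f$ is $1$-Lipschitz. ∎

**Corollary 9.** *For admissible $\lambda,v$ there is a probability measure $\nu_{\lambda,v}$ such that $\nu_{\chi(\varepsilon\cdot),\lambda,v}\to\nu_{\lambda,v}$ for every $\chi$ as in Theorem A. If the functions $\lambda_n$ satisfy (2.1) with a common $A$ and $\lambda_n\to\lambda$ almost everywhere, then $\nu_{\lambda_n,v}\to\nu_{\lambda,v}$.*

*Proof.* Put $k_T(s)=p(s/4T)$, which equals $1$ on $[0,T]$. By Proposition 8, the measures $\nu_{k_T,\lambda,v}$ converge at rate $T^{-\theta}$, uniformly in $\lambda$. Call the limit $\nu_{\lambda,v}$.

For fixed $T$, dominated convergence gives $\nu_{k_T,\lambda_n,v}\to\nu_{k_T,\lambda,v}$. Here the potentials are uniformly bounded below because $|\gamma|\le C_T\lambda_n$ for a constant depending on $T$. This proves the second claim.

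The functions $\chi(\varepsilon\cdot)k_T$ are admissible with common constants. Compare $\chi(\varepsilon\cdot)k_T$ with $\chi(\varepsilon\cdot)k_{T'}$ and let $T'\to\infty$ at fixed $\varepsilon$. By dominated convergence on the probability space of $\Phi$,

$$d_{\rm BL}\big(\nu_{\chi(\varepsilon\cdot),\lambda,v},\,\nu_{\chi(\varepsilon\cdot)k_T,\lambda,v}\big)\lesssim T^{-\theta}.$$

For fixed $T$, the second measure tends to $\nu_{k_T,\lambda,v}$ as $\varepsilon\to0$. This proves the first claim. ∎

### Proof of Theorem A

Put $\nu=\nu_{\lambda_0,v}$. It inherits from the approximations its invariance under isometries and under $\phi\mapsto-\phi$.

For constant coupling, $\|U_\infty\|_{H^{-1}}^4\lesssim Q$. So Corollary 7 applies to $\Psi=\eta\|X_\infty\|_{H^{-1}}^4$ when $\eta$ is small. The bound passes to $\nu$ by lower semicontinuity. (In the flat case, quartic tails are due to Hairer and Steele [HS].)

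By Lemma 5, Corollary 7 also applies to $\Psi=\langle X_\infty,f\rangle^2$ for smooth $f$. Hence, for every $a>0$,

$$
\sup\Big\{\int e^{\phi(f)^2}d\nu:\ \|f\|_1+\|f\|_{H^{-9/10}}\le a\Big\}<\infty. \tag{4.1}
$$

The optimal control represents $\nu_{k_T,\lambda_0,v}$ as the law of $X_\infty+Z$, where $Z=Y_\infty+U_\infty$ satisfies $\mathbb E\|Z\|_2^2\lesssim1$. Let $\Pi$ be a finite-rank spectral projection of $D$ and let $T\to\infty$. We obtain

$$
\int\|\Pi\phi\|_2^2\,d\nu\lesssim1+\operatorname{tr}(\Pi D^{-2}), \tag{4.2}
$$

and, for all $a,a'>0$,

$$\nu(\|\Pi\phi\|_2<a)\le\mathbb P(\|\Pi\Phi\|_2\le a+a')+O(a'^{-2}).$$

Almost surely $\Phi\notin L^2$. Letting $\Pi\uparrow1$ and then $a'\to\infty$ gives $\nu(L^2(M))=0$.

If $\nu$ were Gaussian, (4.1) would force every $\phi(f)$ to have variance zero. By symmetry $\nu$ would be the point mass at $0$, contradicting $\nu(L^2(M))=0$. ∎

## 5. Proof of Theorem B

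Put $h(x)=d(x,\Sigma)$. For $0<\delta\le1$ define

$$\lambda_\delta=\lambda_0\min(1,h/\delta)^6.$$

*Step 1: these couplings satisfy (2.1) uniformly in $\delta$.* The integrability condition holds because $\int h^{-1/2}<\infty$.

Let $\square$ be a cell of diameter $r$. If $\sup_\square h\ge2r$, then $h\ge\frac12\sup_\square h$ throughout $\square$. Otherwise, note that $|\square|\asymp r^3$ and $|\square\cap\{h\le\kappa r\}|\lesssim\kappa r^3$, since $\Sigma$ is a compact smooth hypersurface. So for a small fixed $\kappa$, we have $h\ge\frac\kappa2\sup_\square h$ on at least half of $\square$. In both cases the last condition in (2.1) follows.

By Corollary 9, $\nu_{\lambda_\delta,v}\to\nu$ as $\delta\to0$. Consider bounded continuous functions $F$ of finitely many $\phi(f_i)$, with $f_i\in C_c^\infty(M_+)$. They are dense in $\mathcal F(M_+)$. It therefore suffices to prove $\int\overline{\sigma F}F\,d\nu_{\lambda_\delta,v}\ge0$ for such $F$ and fixed $\delta$.

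*Step 2: a reflection positive approximation.* Choose $\chi$ even, with Fourier transform supported in $[-1,1]$. By finite propagation speed for $\cos(tD)$, the kernel of $\chi(\varepsilon D)$ is supported in $\{d\le\varepsilon\}$. Put $\phi_\varepsilon=\chi(\varepsilon D)\Phi$ and split

$$V(\phi_\varepsilon)=V_++V_-+V_0,$$

where $V_\pm$ is the integral over $M_\pm\cap\{h>\varepsilon\}$ and $V_0$ is the integral over $\{h\le\varepsilon\}$.

All coefficients of $V$ are $\sigma$-invariant, so $V_-=\sigma V_+$. For small $\varepsilon$, the variable $F(\phi_\varepsilon)e^{-V_+}$ is bounded and depends only on $\Phi$ in $M_+$.

Let $\rho$ and $\rho'$ be the law of $\Phi$ weighted by $e^{-V}$ and by $e^{-V_+-V_-}$ respectively, and normalized. The free field is reflection positive ([Di, JR]; see also [GJ2, Theorem 6.2.2]). Hence

$$
\int\overline{\sigma F(\phi_\varepsilon)}\,F(\phi_\varepsilon)\,d\rho'\ge0. \tag{5.1}
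$$

*Step 3: the strip is negligible.* The bound on $\dot C_t$ in (2.3) and the decay of $\chi$ give $|C(x,y)|\lesssim\min(\varepsilon^{-1},d^{-1})$. In particular $|\gamma|\lesssim\varepsilon^{-1}\lambda_\delta$. So the integrand of $V$ is bounded below by $-O(\varepsilon^{-2})$, and its absolute value is $\lesssim\lambda_\delta(\phi_\varepsilon^4+\varepsilon^{-2})$.

Both normalizing constants are at least $1$ by Jensen's inequality. Thus $\rho$ and $\rho'$ have densities at most $e^{O(\varepsilon^{-2})}$. Under either measure,

$$\operatorname{Prob}(|\phi_\varepsilon(x)|>y)\le2\exp\big(c_1\varepsilon^{-2}-c_2\varepsilon y^2\big),$$

so $\phi_\varepsilon(x)^4$ has expectation $O(\varepsilon^{-6})$.

The strip has volume $O(\varepsilon)$, and $\lambda_\delta\le\lambda_0(\varepsilon/\delta)^6$ on it. Hence $|V_0|$ has expectation $O_\delta(\varepsilon)$ under both measures. Therefore

$$
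\operatorname{Ent}(\rho'|\rho)+\operatorname{Ent}(\rho|\rho')=\int V_0\,d\rho'-\int V_0\,d\rho\longrightarrow0.
$$

By Pinsker's inequality, $\|\rho-\rho'\|_{\rm TV}\to0$. The law of $\phi_\varepsilon$ under $\rho$ converges to $\nu_{\lambda_\delta,v}$ by Corollary 9. Letting $\varepsilon\to0$ in (5.1) completes the proof. ∎

## 6. Proof of Theorem C

The group $\mathrm O(4)$ acts unitarily and continuously on $L^2(\nu)$, with $g\mathcal F(O)=\mathcal F(gO)$. We have $\|[F]\|\le\|F\|_{L^2(\nu)}$. By the tail bound in Theorem A, the polynomials in the fields $\phi(f)$, $f\in C_c^\infty(O)$, are dense in $\mathcal F(O)$ and are smooth vectors for this action.

Let $\mathrm{SO}(3)$ be the stabilizer of the pole $e_0$. Let $r_s$ be the rotation of the $(x_0,x_1)$-plane with $r_se_1=\cos s\,e_1+\sin s\,e_0$. Put $I=\mathbb S^2\cap\{x_1>0\}$. The sets $r_sI$, $0<s<\pi$, foliate $\mathbb S^3_+$.

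### 6.1 Time-zero fields

By Schur's lemma, the covariance of $\nu$ is a scalar on the spherical harmonics of degree $n$. This space has dimension $(n+1)^2$, and $D=n+1$ on it. So (4.2) gives

$$\int\phi(f)^2\,d\nu\lesssim\|f\|_{H^{-1}}^2 .$$

For real $h\in L^2(\mathbb S^2)$, the surface measure $h\delta_{\mathbb S^2}$ lies in $H^{-9/10}$. It is a limit there of smooth functions supported near $\operatorname{supp}h$, on either side of the equator, and bounded in $L^1$. Thus

$$\phi_0(h)=\phi(h\delta_{\mathbb S^2})$$

is a well-defined, $\sigma$-invariant element of $\mathcal F(\mathbb S^3_+)$. Multiplication by $e^{i\phi_0(h)}$ therefore induces a unitary $A(h)$ on $\mathcal H$. It is strongly continuous in $h$, and $A(h+h')=A(h)A(h')$.

Slicing test functions along the foliation shows that the variables $r_s\phi_0(h)$, with $h\in L^2(I)$ and $0\le s\le\pi$, generate the $\sigma$-algebra of $\mathbb S^3_+$. In particular $\phi_0\ne0$. By (4.1) and Fatou's lemma, $\int e^{a\phi_0(h)^2}d\nu<\infty$ for all $a$. So no nonzero $\phi_0(h)$ is Gaussian. This proves (4).

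### 6.2 The Lorentz group

This step is in the spirit of [FOS, MNO]. Write $\mathfrak{so}(4)=\mathfrak k\oplus\mathfrak q$ for the $\pm1$-eigenspaces of $\operatorname{Ad}\sigma$. The Lie algebra acts on polynomials by derivations $\partial(y)$. By invariance of $\nu$, these are skew-symmetric for $y\in\mathfrak k$ and symmetric for $y\in\mathfrak q$, with respect to the form defining $\mathcal H$. So they descend to the quotient, where $\mathfrak k\oplus i\mathfrak q\cong\mathfrak{so}(1,3)$ acts by skew-symmetric operators.

Let $\mathcal D\subset\mathcal H$ be the image of the polynomials in fields $\phi(f)$ with $\mathrm{SO}(3)$-finite $f\in C_c^\infty(\mathbb S^3_+)$. This space is dense and invariant, and its vectors are analytic for $\mathfrak k$.

Let $y\in\mathfrak q$ and $[F]\in\mathcal D$. For small $s,s'$, the function $\varphi(s)=\langle[F],[e^{sy}F]\rangle$ satisfies

$$\varphi(s+s')=\langle[e^{sy}F],[e^{s'y}F]\rangle .$$

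By Widder's theorem [Wi], a continuous function for which $\varphi(s+s')$ is a positive definite kernel is a Laplace transform, hence analytic. Since $\|\partial(y)^n[F]\|^2=\varphi^{(2n)}(0)$, the vector $[F]$ is analytic for $y$.

By [FSSS], a skew-symmetric Lie algebra representation on a dense invariant domain of vectors analytic for each element of a basis integrates to the simply connected group. On $\mathrm{SU}(2)$ the integrated representation is the geometric action of $\mathrm{SO}(3)$. It therefore descends to a representation $\mathsf U$ of $\mathrm{SO}_{1,3}(\mathbb R)_0$, and it fixes $\Omega$.

Define

$$
\mathfrak A(O)=\big\{\mathsf U(g)A(h)\mathsf U(g)^{-1}:\ h\in C^\infty(\mathbb S^2,\mathbb R),\ g\operatorname{supp}h\subset O\big\}''.
$$

Isotony and (1) are immediate. Additivity follows from partitions of unity.

### 6.3 The wedge algebra

Let $\mathcal B_0$ be the $\sigma$-algebra generated by $\phi_0(h)$, $h\in L^2(I)$. By Theorem B and §6.1, the data $(\nu,\mathcal B_0,r_s,\sigma)$ form a $2\pi$-periodic, Osterwalder–Schrader positive path space. The Klein–Landau reconstruction theorem [KL] (see also [GeJ, Sections 5–6]) gives the following.

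**(K1)** There is a self-adjoint $L$ on $\mathcal H$ such that $e^{-sL}[F]=[r_sF]$ whenever $F$ is measurable for $\bigvee_{a\le s'\le b}r_{s'}\mathcal B_0$ and both $[a,b]$ and $[a+s,b+s]$ lie in $[0,\pi]$.

**(K2)** The vector $\Omega$ is cyclic and separating for

$$\mathcal M=\{e^{itL}A(h)e^{-itL}:t\in\mathbb R,\ h\in L^2(I)\}''.$$

The modular operator is $e^{-2\pi L}$. The modular conjugation is $[F]\mapsto[\,\overline{r_\pi\sigma F}\,]$.

Since $r_\pi\sigma$ is the reflection in $x_1$, Tomita's theorem gives

$$
\mathcal M'=\{e^{itL}A(h)e^{-itL}:t\in\mathbb R,\ h\in L^2(-I)\}''. \tag{6.1}
$$

Differentiating (K1) on $\mathcal D$, which consists of analytic vectors, shows that $e^{itL}=\mathsf U(\Lambda_t)$. Here $\Lambda_t$ is the boost of rapidity $t$ in the $(x_0,x_1)$-plane; this fixes the sign in the identification $\mathfrak k\oplus i\mathfrak q\cong\mathfrak{so}(1,3)$.

**Lemma 10.** *For every nonempty open $O\subset\mathbb S^3_+$, the space $[\mathcal F(O)]$ is dense in $\mathcal H$.*

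*Proof.* For $A_i\in L^\infty(\mathcal B_0)$, (K1) gives

$$[r_{s_1}A_1\cdots r_{s_n}A_n]=e^{-s_1L}A_1e^{-(s_2-s_1)L}A_2\cdots A_n\Omega .$$

By (K2) and Araki's multiple analyticity theorem [Ar], this vector is real analytic on $0<s_1<\dots<s_n<\pi$. Suppose $O$ contains $\bigcup_{a<s<b}r_sI'$, with $I'\subset I$ open. It follows that the closure of $[\mathcal F(O)]$ contains $[\mathcal F(\bigcup_{0<s<\pi}r_sI')]$.

Identify $\mathbb S^3_+$ with the unit ball through $(x_1,x_2,x_3)$. The arcs $s\mapsto r_sx$ become the chords parallel to $e_1$, with midpoint at $s=\pi/2$. By rotation invariance we may enlarge sets in this way along chords of any direction.

First use the direction of a diameter that meets $O$. This gives a tube around that diameter. Next use a perpendicular direction, with $s$ near $\pi/2$. This gives a slab around an equatorial disc. The third direction then gives the whole ball. ∎

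### 6.4 Localized vectors have little spin

Let $B(x,\rho)$ denote a geodesic ball in $\mathbb S^3$.

**Lemma 11.** *Let $0<\rho<\pi/2$ and $s_0=\pi/2-\rho$. If $F\in\mathcal F(B(e_0,\rho))$ lies in the spin-$j$ isotypic subspace for $\mathrm{SO}(3)$, then*

$$
\|e^{-sL}[F]\|\le(\sin\rho)^{\,j(1-|\operatorname{Re}s|/s_0)}\,\|F\|_{L^2(\nu)}\qquad(|\operatorname{Re}s|\le s_0).
$$

*Proof.* By (K1), $\|e^{\pm s_0L}[F]\|\le\|F\|_{L^2(\nu)}$. By log-convexity it suffices to treat $s=0$. Both norms are then $\mathrm{SO}(3)$-invariant, so we may assume that $F$ has weight $j$ for the rotations of the $(x_1,x_2)$-plane. By density we may also assume that $F$ is a polynomial.

Let $M_{12}$ be the symmetric generator of these rotations, and let $L_2$ be the analogue of $L$ for the $(x_0,x_2)$-plane. On classes of polynomials,

$$[L,L_2]=\pm iM_{12},\qquad[L_2,M_{12}]=\pm iL.$$

The signs will not matter. Assume $[F]\neq0$. For real $|s|<s_0$, put $\xi_s=[r_sF]=e^{-sL}[F]$. Conjugating the weight equation for $F$ by $r_s$ gives

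$$
(\cos s\,M_{12}\pm i\sin s\,L_2)\,\xi_s=j\,\xi_s. \tag{6.2}
$$

Write $\langle\cdot\rangle$ for expectations in the state $\xi_s/\|\xi_s\|$, and put $n(s)=\log\|\xi_s\|$. Then $n'=-\langle L\rangle$ and $n''=2\operatorname{Var}(L)$. Rotation by $\pi$ in the $(x_1,x_2)$-plane shows that $n$ is even. So $n'(0)=0$, and $n'\ge0$ for $s>0$.

Let $s>0$. Pair (6.2) with $\xi_s$ and take real parts. Then pair it with $L_2\xi_s$ and take imaginary parts. This gives

$$\langle M_{12}\rangle=\frac j{\cos s},\qquad\langle L_2^2\rangle=\tfrac12n'\cot s.$$

The uncertainty inequality $\operatorname{Var}(L)\langle L_2^2\rangle\ge\frac14\langle M_{12}\rangle^2$ becomes

$$n'n''\ge j^2\,\frac{\tan s}{\cos^2s}.$$

Hence $n'\ge j\tan s$, and

$$\|[F]\|\le(\cos s)^j\|\xi_s\|\le(\cos s)^j\|F\|_{L^2(\nu)}.$$

Let $s\uparrow s_0$. ∎

### 6.5 Locality

**Lemma 12.** *Let $p,q\in I$ and $t\in\mathbb R$, with $p$ and $\Lambda_tq$ spacelike separated. There is $\rho>0$ such that $A(h)$ commutes with $e^{itL}A(h')e^{-itL}$ whenever $h$ and $h'$ have compact supports in $I\cap B(p,\rho)$ and $I\cap B(q,\rho)$.*

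*Proof. Step 1: a holomorphic Cartan decomposition.* Put

$$\zeta(s)=p\cdot r_sq=p_1q_1\cos s+p_2q_2+p_3q_3 .$$

Spacelike separation means $\zeta(it)<1$. Since $p_1q_1>0$, we have $\zeta\in(-1,1)$ on the whole segment $[-it,it]$. Choose a thin convex neighbourhood $\mathcal O$ of this segment, invariant under conjugation. On $\mathcal O$ the function $z(s)=\arccos(-\zeta(s))$ is holomorphic, with $\delta\le\operatorname{Re}z\le\pi-\delta$ for some $\delta>0$.

Choose $g_1,g_2\in\mathrm{SO}(4)$ with $g_1e_0=-p$ and $g_2e_0=q$. Put $g(s)=g_1^{-1}r_sg_2$. Then

$$g(s)e_0=\cos z(s)\,e_0-\sin z(s)\,\omega(s),$$

where $\omega:\mathcal O\to\mathbb C^3$ is holomorphic and $\omega^\top\omega=1$. Solve

$$\dot\kappa_1=(\dot\omega\,\omega^\top-\omega\,\dot\omega^\top)\kappa_1,\qquad\kappa_1(0)\in\mathrm{SO}(3),\quad\kappa_1(0)e_1=\omega(0).$$

Then $\kappa_1(s)e_1=\omega(s)$, and so

$$g(s)=\kappa_1(s)\,r_{z(s)}\,\kappa_2(s)$$

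with holomorphic maps $\kappa_i:\mathcal O\to\mathrm{SO}(3,\mathbb C)$ that are real for real $s$. After shrinking $\mathcal O$, the elements $\kappa_i(s)^{\pm1}$ act in the spin-$j$ representation with norm at most $C_0^j$. The constants $\delta$ and $C_0$ depend only on $p,q,t$.

*Step 2: analytic continuation.* Let $\Psi_1\in\mathcal F(B(p,\rho))$ and $\Psi_2\in\mathcal F(B(q,\rho))$, with $\rho\le\delta/4$. Write $\Psi_1=g_1\overline{\sigma F_1}$ and $\Psi_2=g_2F_2$, where $F_i\in\mathcal F(B(e_0,\rho))$. Let $F_i^{(j)}$ be their spin components. For small real $s$, invariance and (K1) give

$$
E(s):=\int\Psi_1\cdot r_s\Psi_2\,d\nu=\sum_{j,j'}\Big\langle e^{-z(\bar s)L/2}\big[\kappa_1(\bar s)^{-1}F_1^{(j)}\big],\ e^{-z(s)L/2}\big[\kappa_2(s)F_2^{(j')}\big]\Big\rangle .
$$

Each term on the right is holomorphic on $\mathcal O$. By Lemma 11 it is bounded by

$$\big(C_0(\sin\rho)^{\delta/2\pi}\big)^{j+j'}\|F_1\|_{L^2(\nu)}\|F_2\|_{L^2(\nu)}.$$

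Fix $\rho$ so small that $C_0(\sin\rho)^{\delta/2\pi}<1$. Then $E$ extends holomorphically to $\mathcal O$, for all such $\Psi_1,\Psi_2$.

*Step 3: the two operator orderings.* Let $O$ be a ball with closure in $\mathbb S^3_+\cap B(p,\rho)$. Let $F,G\in\mathcal F(O)$ be bounded, and take

$$\Psi_1=\overline{\sigma F}\,e^{i\phi_0(h)}\,G,\qquad\Psi_2=e^{i\phi_0(h')}.$$

For some $\eta>0$, (K1) gives

$$
E(s)=\begin{cases}\big\langle e^{-\bar sL}A(h)^*[F],\ A(h')e^{sL}[G]\big\rangle,&0\le s<\eta,\\[2pt]
\big\langle e^{-\bar sL}[F],\ A(h')e^{sL}A(h)[G]\big\rangle,&-\eta<s\le0.\end{cases}
$$

By the spectral theorem, the two expressions are holomorphic in the strips $0<\pm\operatorname{Re}s<\eta$ and continuous up to the imaginary axis. By Step 2 and the identity theorem, both equal $E(-it)$ at $s=-it$. Thus

$$\big\langle[F],\ [A(h),e^{itL}A(h')e^{-itL}]\,[G]\big\rangle=0.$$

By Lemma 10 the commutator vanishes. ∎

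*Proof of (2).* Every element of $\mathrm{SO}_{1,3}(\mathbb R)_0$ lies in $\mathrm{SO}(3)\Lambda_t\mathrm{SO}(3)$ for some $t$, and rotations permute the operators $A(h)$. So it suffices to show that $A(h)$ commutes with $e^{itL}A(h')e^{-itL}$ when $\operatorname{supp}h$ and $\Lambda_t\operatorname{supp}h'$ are spacelike separated.

By $L^2$-continuity and additivity in $h$ and $h'$, we may assume that each has compact support in $I$ or in $-I$.

* If they lie on opposite sides, use (6.1).
* If both lie in $I$, use Lemma 12, compactness of $\operatorname{supp}h\times\operatorname{supp}h'$, and fine partitions of unity.
* If both lie in $-I$, rotate by $\pi$ in the $(x_1,x_2)$-plane to reach the previous case.

*Proof of (3).* By definition and (6.1), $\mathcal M\subset\mathfrak A(\mathcal W)$ and $\mathcal M'\subset\mathfrak A(-\mathcal W)$. The two wedges are spacelike separated, so (2) forces equality in both inclusions. Now (3) follows from (K2). This completes the proof of Theorem C. ∎
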